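# The exponent 1/4 in the confinement of positive vorticity is optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** The support of a nonnegative, compactly supported planar vorticity grows at most like $t^{1/4}$. We prove matching lower bounds. For the Euler equations, the largest diameter at time $t$ of a vortex patch starting in the unit disc is $t^{1/4-o(1)}$. For the Euler-$\alpha$ equations, we construct a single nonnegative measure whose support has diameter comparable to $(1+t)^{1/4}$ for all $t\ge0$. We also show that well-prepared patches of size $\varepsilon$ stay concentrated for times $\varepsilon^{-N}$, for any $N$, even when their centres move chaotically.

## 1. Introduction

Identify $\mathbb R^2$ with $\mathbb C$. The Euler equations are
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\mu,\qquad \mu=\omega/2\pi,\qquad K(x)=i/\bar x .$$
In the Euler-$\alpha$ equations, $\omega$ is the unfiltered vorticity and $K$ is replaced by $K_\alpha(x)=\gamma(|x|/\alpha)K(x)$. Here $\gamma(r)=1-r\mathrm K_1(r)$, with $\mathrm K_1$ the modified Bessel function. These equations are globally well posed for finite measures [OS].

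### Known results

Let $\omega_0\ge0$ have compact support. For Euler, Marchioro [Mar] proved that the diameter of the support is $O(t^{1/3})$. Iftimie, Sideris and Gamblin [ISG] obtained $O((t\log t)^{1/4})$, and Serfati [Ser] obtained the same power with iterated logarithms. The best bound is due to Cao, Fan and Wang [CFW]:
$$R(t)^2\le R(0)^2+C\sqrt{Jt}.\tag{1.1}$$
Here $R$ is the radius of the support and $J$ the moment of inertia, both about the centre of vorticity, and $C$ is absolute. For Euler-$\alpha$ with measure data, Ambrose, Lopes Filho and Nussenzveig Lopes [ALN] proved the bound $O((t\log t)^{1/4})$.

These works leave open whether the exponent can be lowered. The known examples of linear growth, starting with [ISG], use both signs of vorticity or a boundary. The recent preprint [FGL] also concerns large diameter growth of patches. I did not have access to its full text, so I make no comparison with it and use nothing from it.

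### New results

Let $\mathcal D(t)$ be the supremum of $\operatorname{diam}\operatorname{supp}\omega(t)$ over Euler solutions with $0\le\omega_0\le\mathbf 1_{B_1}$.

**Theorem 1 (Euler).** There is an absolute constant $c>0$ with the following property. For every $N$ and every $0<m<m_0(N)$, there is a smooth simply connected domain $\Omega\subset B_1$ of area $m$ whose evolution as a patch of vorticity $1$ satisfies
$$\operatorname{diam}\Omega(t)\ge c\,(1+mt)^{1/4}\qquad\text{for all }0\le t\le m^{-N}.$$
Consequently $\log\mathcal D(t)/\log t\to1/4$ as $t\to\infty$.

Since $J\le m$, these patches saturate (1.1), up to a constant, on the whole time interval.

**Theorem 2 (Euler-$\alpha$).** Let $\alpha>0$.

(a) For every nonnegative, compactly supported finite measure $\omega_0$, we have $\operatorname{diam}\operatorname{supp}\omega(t)\le C(1+t)^{1/4}$.

(b) There is such a measure for which $\operatorname{diam}\operatorname{supp}\omega(t)\ge c(1+t)^{1/4}$ for all $t\ge0$, with $c>0$.

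Theorem 2 determines the exact rate in the setting of [ALN]. Theorem 1 concerns a family of solutions. I do not prove that a single Euler solution with bounded nonnegative vorticity has unbounded support.

To state the third result, let $X_n$ be the set of $z\in\mathbb C^n$ with distinct entries and $\sum z_j=0$. Put
$$V_0(z)_j=\sum_{k\ne j}\frac{i}{\bar z_j-\bar z_k},\quad H_0=\sum_{j<k}\log|z_j-z_k|,\quad I_0=\sum|z_j|^2,\quad Q_0=\sum z_j^2 .$$
*Symmetric* will mean invariant, or equivariant, under rotations and permutations.

**Theorem 3 (long-time concentration).** Fix integers $n\ge2$, $N\ge1$ and a compact set $\mathcal C\subset X_n$. There is a symmetric neighbourhood $U\Subset X_n$ of $\mathcal C$ and, for small $\varepsilon$, there are

- domains $O_j(z)$ of area $\pi$ and centroid $0$, smooth in $z\in U$ and converging smoothly to the unit disc as $\varepsilon\to0$;
- symmetric $V,H,I$ converging to $V_0,H_0,I_0$ in $C^1(U)$,

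with the following property. Take $z^0\in\mathcal C$, solve Euler with $\omega_0=2\varepsilon^{-2}\sum_j\mathbf 1_{z_j^0+\varepsilon O_j(z^0)}$, and let $z_j(t)$ be the centroid of the $j$-th patch. For $0\le t\le\varepsilon^{-N}$ we have $z(t)\in U$, the boundary of the $j$-th patch lies within $\varepsilon^{3N}$ of $z_j+\varepsilon\,\partial O_j(z)$, and
$$|\dot z-V(z)|+|H(z)-H(z^0)|+|I(z)-I(z^0)|\le\varepsilon^{3N}.$$

For general configurations, concentration was known for logarithmic times [BM], and for a fixed power of $1/\varepsilon$ for nearly circular vortices [Mey]. Those results allow more general data. Global solutions are known near special motions; see for example [HHM].

### Method and tools

A distant particle is moved radially by the quadrupole moment $Q=\int x^2d\mu$. It escapes at the rate $t^{1/4}$ if $Q$ contains an oscillation whose frequency decreases like $t^{-1/2}$ (§2). Four identical point vortices can be steered to produce this oscillation forever (§3). We then replace the points by patches (§§4–5), or add infinitely many light atoms (§6).

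Chaos in the four-vortex problem goes back to Ziglin [Zig]. Producing drift by symbolic dynamics is in the spirit of [GT, NMA]. Section 4 combines high-order approximate solutions, as in [Gal], with a moving version of the stability functional of [WP, SV].

We use the following standard facts.

1. Yudovich solutions conserve energy, centre and moment of inertia. If uniformly bounded data with uniformly bounded supports converge in $L^1$, their flows converge uniformly on bounded time intervals [MP].
2. The logarithmic potential of a smooth domain is $C^{1,1}$, and smooth up to the boundary from each side. A single layer potential with smooth density is Lipschitz. The bounds are uniform in smooth compact families.
3. *Melnikov's theorem* [Pal]. Let a planar system $\zeta'=f(\zeta)$ have a first integral $\mathcal J$ and a homoclinic solution $\zeta^0$ to a hyperbolic saddle. Add $\epsilon g(\zeta,\psi)$, periodic in the time $\psi$ and possibly depending smoothly on a further small parameter. Suppose that
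$$\psi_0\mapsto\int d\mathcal J(\zeta^0(\psi))\,g(\zeta^0(\psi),\psi+\psi_0)\,d\psi$$
has a simple zero at $0$. Then for small $\epsilon\neq0$ the period map has a hyperbolic fixed point with a transverse homoclinic orbit. These converge to the unperturbed ones, with uniformly exponential tails. The closure of the orbit is a hyperbolic set.

Auxiliary letters are reused between sections. The symbol $\Delta$ always denotes a difference between two solutions.

## 2. An escaping particle

Fix $q>0$, $A\ge1$ and $\Gamma\in[4,5]$. For large $\rho_0$ put
$$\rho(t)=(\rho_0^4+2qt)^{1/4},\qquad \vartheta(t)=\int_0^t\Gamma\rho^{-2}.$$
Consider a velocity field that has a continuous flow in $|x|\ge A$ and satisfies there
$$\Big|u(x,t)-\frac{i\Gamma}{\bar x}-\frac{i\,\overline{Q(t)}}{\bar x^3}\Big|\le\frac A{|x|^4},\qquad |Q|\le A.\tag{2.1}$$
Along a trajectory $x=re^{i\theta}$,
$$\dot r=r^{-3}\operatorname{Im}(Qe^{-2i\theta})+O(r^{-4}),\qquad\dot\theta=\Gamma r^{-2}+O(r^{-4}).\tag{2.2}$$

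**Lemma 4.** Suppose that on $[0,T)$, $T\le\infty$,
$$Q=qe^{2i\vartheta}+\dot b+\mathfrak e,\tag{2.3}$$
with $|b|\le A$ and $|\mathfrak e|\le A\rho_0^{-1/2}$. If $\rho_0$ is large in terms of $q$ and $A$, some trajectory satisfies $|r-\rho|\le1$ on $[0,T)$.

*Proof.* Put $\xi=2(\theta-\vartheta)$ and $p=-4\Gamma\big(r-\rho-\rho^{-3}\operatorname{Im}(be^{-2i\theta})\big)$. Since $\dot\rho=q/(2\rho^3)$, (2.2) gives, for $|p|\le1$,
$$\rho^3\dot\xi=p+o(1),\qquad\rho^3\dot p=4\Gamma q\,(\sin\xi+\tfrac12)+o(1),$$
uniformly as $\rho_0\to\infty$. The limiting field has a saddle at $(-\pi/6,0)$. Fix a small square about it in eigen-coordinates. For large $\rho_0$, the field points strictly outward on two opposite sides and strictly inward on the other two.

Take a segment of initial points joining the two exit sides. The points that leave before time $T$ through one side or through the other form two disjoint, nonempty, relatively open sets. By connectedness some point does not leave. ∎

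## 3. Steering four vortices

### 3.1. Three vortices

Write three unit vortices with zero sum as $\xi_k=ae^{2\pi ik/3}+be^{-2\pi ik/3}$. Put $P=ab$ and $d=a^3-b^3$. Then $\sum\xi_k^2=6P$, $\sum|\xi_k|^2=3(|a|^2+|b|^2)$, and $\prod_{j<k}(\xi_j-\xi_k)$ is a constant multiple of $d$. The equations of motion are
$$\dot a=i\bar a^2/\bar d,\qquad\dot b=-i\bar b^2/\bar d .$$

Work on the level $|d|=2$, $|a|^2+|b|^2=2$, and write $|a|^2=1+x$, $y=x^2$. Then $\operatorname{Re}(\bar a^3b^3)=3y-1$ and $\dot x=\frac12\operatorname{Im}(\bar a^3b^3)$. Hence $\dot y^2=y^2(3-6y-y^2)$. This gives a solution with
$$\frac1y=1+\frac2{\sqrt3}\cosh\sqrt3t,\qquad P=\sqrt{1-y}\,e^{i\psi},\qquad\dot\psi=1-\frac y2-\frac{y^2}{1-y},\qquad\psi(0)=0.\tag{3.1}$$
Here $y<1/2$, so $1/4<\dot\psi\le1$.

The construction rests on the inequality
$$\mathcal K_0:=\int_{\mathbb R}(P+i\dot P)\,dt=2\int_0^\infty(\sqrt{1-y}-\dot\psi)\cos\psi\,dt>0.\tag{3.2}$$
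The two integrals are equal because $i\dot P+\dot\psi e^{i\psi}$ is the derivative of $i(\sqrt{1-y}-1)e^{i\psi}$, and $\psi$ is odd.

To prove positivity, note that $0\le1-y/2-\sqrt{1-y}\le y^2/4$, so
$$\tfrac34y^2\le\sqrt{1-y}-\dot\psi\le2y^2 .$$
The last integrand in (3.2) is nonnegative on $[0,\pi/2]$. On $[0,1/2]$ we have $y\ge1/3$ and $\cos\psi\ge7/8$. Everywhere $y\le\sqrt3e^{-\sqrt3t}$. Thus
$$\mathcal K_0/2\ge\tfrac7{192}-\sqrt3e^{-\sqrt3\pi}>0.036-0.008>0 .$$

Write $P=w^2$ and $a^3+b^3=2w^3\zeta$. The $\xi_k$ are the roots of $\xi^3-3w^2\xi-2w^3\zeta$. So $(w,\zeta)$ are coordinates on a double cover of the unordered triples near (3.1), and $\zeta$ is invariant under rotations and dilations.

With $\psi$ as time, $\zeta$ solves an autonomous planar system with the first integral
$$\mathcal J(\zeta)=\log(|a|^2+|b|^2)-\tfrac23\log|d| .$$
Along (3.1), $|a^3+b^3|^2=12y$ tends to zero exponentially in both time directions. Hence $\zeta=0$ is a hyperbolic saddle and (3.1) is a homoclinic loop.

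### 3.2. A distant fourth vortex

For $z\in X_4$, let $\xi_1,\xi_2,\xi_3,Z$ be the positions relative to the mean of the first three vortices. Then $Q_0=6P+\frac34Z^2$ and $I_0=\sum|\xi_k|^2+\frac34|Z|^2$. For large $|Z|$,
$$\dot\xi_k=\sum_{j\ne k}\frac i{\bar\xi_k-\bar\xi_j}-\frac{i\bar\xi_k}{\bar Z^2}+O(|Z|^{-3}),\qquad\dot Z=4i\Big(\frac1{\bar Z}+\frac{2\bar P}{\bar Z^3}\Big)+O(|Z|^{-4}),\tag{3.3}$$
and $H_0=c_0+\log|d|+3\log|Z|+O(|Z|^{-2})$ for a constant $c_0$.

For large $\ell$, let $\mathcal M$ be the compact level set
$$H_0=H_*:=c_0+\log2+3\log\ell,\qquad I_0=I_*:=\tfrac34\ell^2 .$$
Put $\Phi=2\arg Z$, and now let $\psi=2\arg w-\Phi$. Near the loop, $(\zeta,\psi,\Phi,H_0,I_0)$ are local coordinates. On $\mathcal M$ we have $|Z|/\ell=1+O(\ell^{-2})$ and $|d|=2+O(\ell^{-2})$, smoothly in $(\zeta,\psi,1/\ell)$. So the equation for $d\zeta/d\psi$ is a $4\pi$-periodic perturbation, of size $\ell^{-2}$, of the planar system.

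An additional strain $\dot\xi_k=\sigma\bar\xi_k$ adds $(\sigma\bar b,\sigma\bar a)$ to $(\dot a,\dot b)$. On the loop it therefore gives
$$\dot{\mathcal J}=2\operatorname{Re}(\bar\sigma P)-2\operatorname{Re}\frac{\sigma(a^2\bar b-b^2\bar a)}d=2\operatorname{Re}\big(\bar\sigma(P+i\dot P)\big),$$
where $\dot P$ is the unperturbed derivative. In (3.3), $\bar\sigma=i/Z^2$. So the Melnikov function is $-2\mathcal K_0\sin\psi_0$.

By (3.2), for large $\ell$ the return map $F$ of the section $\{\psi\equiv0\bmod4\pi\}$ has a hyperbolic fixed point $\zeta_*$ with a transverse homoclinic orbit $(\zeta_n)_{n\in\mathbb Z}$. Let $\tau(\zeta)$ be the return time and $\beta(\zeta)$ the increment of $\Phi$ during one return. Then $\beta=8\ell^{-2}(\tau+o(1))$ in $C^1$. Put $\beta_*=\beta(\zeta_*)$.

We next compute the contribution of the homoclinic excursion to $\int Q_0\,dt$. Let $W_1=\frac3{32i}Z^3\bar Z$ and $\hat P=e^{-i\Phi}P$. By (3.3),
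$$Q_0-\dot W_1=e^{i\Phi}\Big(\tfrac{27}4\hat P-\tfrac94\overline{\hat P}+O(1/\ell)\Big).$$
The integral of this over one return starting at $(\zeta,\Phi)$ has the form $e^{i\Phi}k_1(\zeta)$. As $\ell\to\infty$, $k_1$ converges in $C^1$ to a function $k_0$. We have $k_0(0)=0$, because $\hat P=e^{it}$ at the saddle. Put
$$W=W_1+\frac{k_1(\zeta_*)}{e^{i\beta_*}-1}e^{i\Phi},\qquad k(\zeta)=k_1(\zeta)-k_1(\zeta_*)\frac{e^{i\beta(\zeta)}-1}{e^{i\beta_*}-1}.$$
Over one return,
$$\int(Q_0-\dot W)\,dt=e^{i\Phi}k(\zeta).\tag{3.4}$$
Moreover $k(\zeta_*)=0$, and $k\to k_0$ in $C^1$.

Let $\Phi_n$ be the phases along the homoclinic orbit, with $\Phi_0=0$. The integral of $\dot\psi e^{i\psi}$ between two crossings of the section is zero. So dominated convergence and (3.2) give
$$\mathcal K:=\sum_ne^{i\Phi_n}k(\zeta_n)\longrightarrow\tfrac92\mathcal K_0\qquad(\ell\to\infty).$$
**Fix $\ell$** so large that $\mathcal K\ne0$ and $0<\beta_*<1/10$.

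### 3.3. Words

At each point of the hyperbolic set $\{\zeta_*\}\cup\{\zeta_n\}$, choose centred affine coordinates $(\mathsf u,\mathsf v)$, depending continuously on the point, in which $DF$ is diagonal. We can arrange that it expands $\mathsf u$ by at least $\lambda>1$ and contracts $\mathsf v$ by at least the same factor. The *box* at such a point is $\{|\mathsf u|,|\mathsf v|\le\eta\}$.

We take $\eta$ small, and then $\delta\le\eta^2$ small. They are subject to finitely many conditions below, which involve only the point vortex system.

Fix an integer $j_*$ with $j_*\beta_*>2\pi$. Choose $L=O(\log(1/\eta))$ such that $|\zeta_{\pm L}-\zeta_*|\le\eta^2$. We use the following terms.

- For $1\le j\le j_*$, the *word* $j$ consists of $j$ copies of $\zeta_*$ followed by $\zeta_{-L},\dots,\zeta_L$. A *string* is a finite concatenation of words followed by one $\zeta_*$.
- A *$\delta$-solution* is a curve in $X_4$ with $|\dot z-V_0(z)|+|H_0(z)-H_*|+|I_0(z)-I_*|\le\delta$.
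- A curve *follows* a string if its successive crossings of the section lie in the corresponding boxes. It *loosely follows* the string if they lie in the doubled boxes.
- A *standard family* is a continuous family of curves $z(s,t)$, $|s|\le\eta$, starting on the section with $\Phi=0$ and with $(\mathsf u,\mathsf v)=(s,0)$ in the box of $\zeta_*$.
- A closed parameter interval *realizes* a string if all its members follow the string and their last crossing points join the sides $\mathsf u=\pm\eta$ of the last box.

Between the doubled boxes of consecutive points of a string, $F$ differs from a diagonal map as above by $o(\eta)$ in $C^0$ and by $o(1)$ in $C^1$. A $\delta$-solution obeys $F$ up to $O(\delta)$. So a curve of crossing points that joins the sides $\mathsf u=\pm\eta$ of one box is sent to a curve with a subarc doing the same in the next box. This proves the **covering property**: an interval that realizes a string has a subinterval realizing any prescribed extension, provided the curves concerned remain $\delta$-solutions.

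Suppose a $\delta$-solution follows the word $j$, starting with phase $\Phi$. Summing (3.4) produces a total error $O(\eta(L+j_*)^2)$. Thus, for small $\eta$,
$$\Big|\int(Q_0-\dot W)\,dt-e^{i(\Phi+j\beta_*-\Phi_{-L})}\mathcal K\Big|\le\frac{|\mathcal K|}{10}.\tag{3.5}$$
**Fix $q>0$** so that $2q$ times the longest duration of a word is at most $|\mathcal K|/10$.

Given a target function $G(s,t)$, define the tracking error
$$E(s,t)=\int_0^t\big(Q_0(z)-G\big)\,dt'-W(z(t))+W(z(0)).\tag{3.6}$$

**Lemma 5 (steering).** Let $S$ realize a string. Suppose that, over $S$, the final value of $\Phi$ varies by at most $1/10$ and the final value $E_{\rm old}$ of $E$ varies by at most $C_1$. Suppose the members of $S$ remain $\delta$-solutions, with $|G|\le2q$, for the duration of one more word. Then some subinterval realizes an extension by one word, at the end of which
$$|E_{\rm new}|\le\max\big(B,\ |E_{\rm old}|-|\mathcal K|/2\big),\qquad B:=20(C_1+|\mathcal K|).$$

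*Proof.* Take one parameter in $S$. Choose $j$ so that, for this parameter, the main term in (3.5) makes an angle at most $1/10$ with $-E_{\rm old}$ (any $j$ if $E_{\rm old}=0$). Apply the covering property.

For each parameter in the resulting subinterval, the increment of $E$ is within $|\mathcal K|/5$ of its main term. If $|E_{\rm old}|\le B-2|\mathcal K|$, we are done. Otherwise the main term makes an angle less than $0.3$ with $-E_{\rm old}$, and
$$|E_{\rm new}|-|E_{\rm old}|\le-(\cos0.3-0.2)|\mathcal K|+\frac{(1.2|\mathcal K|)^2}{36|\mathcal K|}\le-\frac{|\mathcal K|}2.\qquad∎$$

**Proposition 6.** There is an absolute constant $A_0$ with the following property. Let $V,H,I$ be symmetric and $\delta$-close to $V_0,H_0,I_0$ in $C^1$ on a fixed neighbourhood of $\mathcal M$. Let a standard family of $\delta$-solutions on $[0,T]$ satisfy
$$|\dot z-V(z)|+|H(z)-H_*|+|I(z)-I_*|\le\sigma,\qquad\sigma(1+T)^2\le\delta .$$
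Then for every continuous $G(t)$ with $|G|\le q$, some member satisfies
$$\Big|\int_0^t(Q_0(z)-G)\,dt'\Big|\le A_0\qquad(0\le t\le T).$$
The case $\sigma=0$, $T=\infty$ is allowed.

*Proof.* Start on the section with $H=H_*$ and $I=I_*$, and flow by $V$ to the next crossing. By symmetry this defines functions $\tilde F,\tilde\tau,\tilde\beta$ of $\zeta$, which are $C^1$-close to $F,\tau,\beta$. The family obeys them up to $O(\sigma)$ at each return.

Compare two members that follow the same string up to crossing $n_1$. Initially $\Delta\mathsf v=0$. The nearly diagonal form of $\tilde F$ gives, by induction,
$$|\Delta\mathsf v_n|\le|\Delta\mathsf u_n|+C\sigma,\qquad|\Delta\mathsf u_{n+1}|\ge\lambda_1|\Delta\mathsf u_n|-C\sigma,$$
where $\lambda_1=(1+\lambda)/2$. Since $|\Delta\mathsf u_{n_1}|\le2\eta$, the crossing points differ by at most $C\eta\lambda_1^{n-n_1}+C\sigma$. Summing increments, the crossing times and phases differ by at most $C\eta\lambda_1^{n-n_1}+Cn\sigma$. Here $C$ is independent of $\eta$.

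So the final phases differ by at most $1/10$. Integrating the resulting bound on $|\Delta z(t)|$, the final values of $E$ differ by at most $C+C\sigma(1+T)^2\le C_1$.

Now apply Lemma 5 repeatedly, starting from $E=0$, until the remaining time is bounded. If $T=\infty$, intersect the nested intervals. Since $Q_0$, $W$ and the durations of the words are bounded, the claim follows. ∎

Together with Lemma 4, this already shows that **four identical point vortices can drive a fluid particle to infinity at the rate $t^{1/4}$.**

## 4. Proof of Theorem 3

Take $U=\{H_0>-C,\ I_0<C\}$ with $C$ large. Dilate space by $1/\varepsilon$ and time by $1/\varepsilon^2$. The patches now have vorticity $2$, area $\pi$ and centroids $z_j/\varepsilon$. We must control them up to time $T=\varepsilon^{-N-2}$. Put $\kappa=22(N+2)$, so that $\varepsilon^\kappa=T^{-22}$. Constants may depend on $N$ and $U$, but not on $\varepsilon$.

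### 4.1. The approximate solution

Near the $j$-th patch write $x=z_j/\varepsilon+y$ and $y=\sqrt{1+2\varrho}\,e^{i\theta}$. The area element is $d\varrho\,d\theta$. A stream function $\Psi$ gives $\dot\theta=\Psi_\varrho$ and $\dot\varrho=-\Psi_\theta$. We seek $O_j=\{\varrho<h_j(\theta;z,\varepsilon)\}$, and denote its boundary points by $y_j(\theta)$ and $x_j(\theta)=z_j/\varepsilon+y_j(\theta)$.

Let $\mathcal P$ be the class of smooth functions of $z$, $\varepsilon$ and one or two angles, each of whose Taylor coefficients at $\varepsilon=0$ is a trigonometric polynomial in the angles. It is closed under:

- products and derivatives;
- divided differences $(g(\theta)-g(\theta'))/(e^{i\theta}-e^{i\theta'})$;
- integration against $\log|e^{i\theta}-e^{i\theta'}|$;
- taking smooth functions of an element whose leading coefficient is independent of the angles.

Suppose $h_j\in\varepsilon\mathcal P$. Then
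$$G_{jk}(\theta,\theta'):=\tfrac1\pi\log|x_j(\theta)-x_k(\theta')|\ \in\ \tfrac1\pi\delta_{jk}\log|e^{i\theta}-e^{i\theta'}|+c_{jk}+\varepsilon\mathcal P,$$
with $c_{jk}$ independent of the angles. Let $\mathsf G$ be the matrix integral operator with this kernel. It will act only on functions of mean zero, so the $c_{jk}$ play no role. At $\varepsilon=0$ it multiplies $e^{im\theta}$ by $-1/|m|$.

Let $u^a$ and $\Psi^a$ be the velocity and stream function of the patches $z_j/\varepsilon+O_j$. The contour formula $u^a(x_j(\theta))=-(\mathsf G\,\partial_\theta y)_j$ shows that the boundary velocity belongs to $\mathcal P$.

Define $\varepsilon V_j$ to be the mean of $u^a$ over the $j$-th patch. The self-interaction cancels, so $V=V_0+O(\varepsilon)$ is smooth and $\sum V_j=0$. Put
$$\mathsf D=\varepsilon^2V\cdot\partial_z,\qquad\Psi_j=\Psi^a-\operatorname{Im}(\varepsilon V_j\bar y),\qquad v_j(\theta)=\partial_\varrho\Psi_j(h_j,\theta)\in1+\varepsilon\mathcal P .$$
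Thus $\Psi_j$ is the stream function in the moving frame. The error in the boundary equation is
$$\mathcal E_j=\mathsf Dh_j+\partial_\theta\big[\Psi_j(h_j(\theta),\theta)\big]\in\mathcal P .$$

**Shapes.** We can choose $h_j\in\varepsilon\mathcal P$ so that $O_j$ has area $\pi$ and centroid $0$, and $\mathcal E=O(\varepsilon^\kappa)$.

Start with $h=0$, and suppose inductively that $\mathcal E=\varepsilon^ke+O(\varepsilon^{k+1})$ with $k\ge1$. The area constraint gives $\int\mathcal E_j\,d\theta=0$. The centroid constraint, the divergence theorem and the definition of $V$ give $\int y_j\mathcal E_j\,d\theta=0$. So $e_j$ has no Fourier modes $0,\pm1$.

The linearization of $\mathcal E$ at $\varepsilon=0$ is the multiplier $i(m-\operatorname{sgn}m)$, which is invertible on the other modes. A correction of order $\varepsilon^k$ therefore removes $e$. By the implicit function theorem, an $O(\varepsilon^{k+1})$ correction of the modes $\pm1$ then restores the centroid. All these steps are symmetric.

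**Weights.** In the same way we solve $\mathsf D\varpi_j+\partial_\theta(v_j\varpi_j)=O(\varepsilon^\kappa)$ with $\varpi_j\in1+\varepsilon\mathcal P$ of mean one. Each error has mean zero, and is removed by inverting $\partial_\theta$. Then $w_j=1/\varpi_j$ satisfies
$$\mathsf Dw_j+v_j\partial_\theta w_j-w_j\partial_\theta v_j=O(\varepsilon^\kappa).$$
Put $\nu=\varrho-h_j(\theta)$, $\phi_j=w_j\nu$ and $b_j=\nabla^\perp\Psi_j$. Taylor expansion on each side of the boundary gives
$$(\mathsf D+b_j\cdot\nabla)\nu=-\mathcal E_j-\nu\,\partial_\theta v_j+O(\nu^2),\qquad b_j\cdot\nabla\theta=v_j+O(|\nu|).$$
Hence
$$(\mathsf D+b_j\cdot\nabla)\phi_j=O(\nu^2+\varepsilon^\kappa).\tag{4.1}$$

### 4.2. Boundary waves

Put $\langle g,f\rangle=\sum_j\int g_jf_j\,d\theta$. The operator $\mathsf S=v+\mathsf G$ is self-adjoint for this bilinear pairing. Let $\mathsf A=\mathsf D+\mathsf S\partial_\theta$. It preserves $\mathcal P^n$, and at $\varepsilon=0$ it is the multiplier $i(m-\operatorname{sgn}m)$.

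Fix $m\ge2$. There are $g^l\in e^{im\theta}\mathbf e_l+\varepsilon\mathcal P^n$, $1\le l\le n$, and a matrix $\Lambda(z,\varepsilon)=i(m-1)\mathrm{Id}+O(\varepsilon)$, such that
$$\mathsf Ag^l=\sum_k\Lambda_{lk}g^k+O(\varepsilon^\kappa).\tag{4.2}$$
Indeed, at each order the mode $m$ of the error is absorbed into $\Lambda$. Any other mode $m'$ is removed by correcting $g^l$, because $m'-\operatorname{sgn}m'\ne m-1$.

The matrix $\Sigma_{lk}=(2\pi im)^{-1}\langle\partial_\theta g^l,\overline{g^k}\rangle$ is Hermitian and equals $\mathrm{Id}+O(\varepsilon)$. When we compute $\mathsf D\Sigma$ from (4.2), the two terms containing $\mathsf S$ cancel by self-adjointness. Thus
$$\mathsf D\Sigma=\Lambda\Sigma+\Sigma\Lambda^*+O(\varepsilon^\kappa).\tag{4.3}$$

Displacing the centroids by $p$, with $\sum p_j=0$, changes the boundary graphs in fixed coordinates, to first order, by
$$(\mathsf Tp)_j=\varepsilon p\cdot\partial_zh_j-\partial_\theta\operatorname{Im}(p_j\bar y_j).$$
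We claim that
$$\langle g^l,\mathsf Tp\rangle=O(\varepsilon^\kappa|p|).\tag{4.4}$$

Take a smooth one-parameter family of solutions of $\dot z=\varepsilon^2V(z)$. Write all the corresponding boundaries as graphs in the coordinates that move with one member. They satisfy the boundary equation up to a smooth $O(\varepsilon^\kappa)$ error. The first variation of the boundary value of the stream function is $\mathsf S$ applied to the variation of the graphs. Differentiating in the parameter at time zero therefore gives, for constant $p$,
$$\mathsf D(\mathsf Tp)+\varepsilon^2\mathsf T(V'p)+\partial_\theta\mathsf S\mathsf Tp=O(\varepsilon^\kappa|p|).$$
By (4.2), the real-linear functionals $c^l=\langle g^l,\mathsf T\,\cdot\,\rangle$ satisfy
$$\Lambda c=\mathsf Dc+\varepsilon^2cV'+O(\varepsilon^\kappa).$$
The matrix $\Lambda$ is invertible at $\varepsilon=0$, and the first two terms on the right carry a factor $\varepsilon^2$. Comparing Taylor coefficients proves (4.4).

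### 4.3. The exact solution

Let $z(t)/\varepsilon$ be the true centroids, and define $p(t)$ by $\dot z=\varepsilon^2V(z)+\varepsilon p$. Let $\chi_j$ be the indicator of the $j$-th true patch minus the indicator of $z_j/\varepsilon+O_j(z)$. Let $\tilde u$ and $\tilde\Psi$ be generated by the vorticity $2\chi$, where $\chi=\sum\chi_j$. Put
$$\mathcal L=\sum_j\int\phi_j\chi_j,\qquad f_j(\theta)=\int\chi_j\,d\varrho,\qquad|f|_M=\max_{j,\,|m|\le M}\Big|\int f_je^{im\theta}d\theta\Big| .$$
Let $d(t)$ be the maximum of $|\nu|$ on the true boundaries. Initially $\mathcal L=d=0$. We work on the maximal interval $[0,t_*]\subset[0,T]$ on which
$$z\in\bar U,\qquad\mathcal L\le T^{-20},\qquad d\le T^{-3}.\tag{4.5}$$

On this interval $\chi$ is supported in $|\nu|\le d$. Since $\nu\chi_j\ge0$, we have $\mathcal L\simeq\int|\nu||\chi|$. Splitting the integrals at $|\nu|=\mathcal L^{1/2}$ and at $|x-x'|=\mathcal L^{1/4}$, respectively, gives
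$$\|\chi\|_1\le C\mathcal L^{1/2},\qquad\|\tilde u\|_\infty\le\sup_x\int\frac{|\chi(x')|}{|x-x'|}dx'\le C\mathcal L^{1/4}.\tag{4.6}$$

For a Lipschitz function $\varphi$ with boundary value $\varphi^\flat(\theta)=\varphi(y_j(\theta))$,
$$\int\varphi\chi_j=\int\varphi^\flat f_j\,d\theta+O(\mathcal L).\tag{4.7}$$
If $\varphi^\flat\in\mathcal P$, this is $O(|f|_M+\mathcal L+\varepsilon^\kappa)$ for some $M$ independent of $\varepsilon$. The velocity of a centroid is a sum of double integrals of a smooth kernel over pairs of different patches. Expanding these in $\chi$ gives
$$|p|\le C\mathcal L^{1/2},\qquad|p|\le C(|f|_M+\mathcal L+\varepsilon^\kappa).\tag{4.8}$$

For smooth $\varphi(y;z)$, the transport of the true patch and the divergence theorem on $O_j$ give the exact identity
$$\begin{aligned}\frac d{dt}\int\varphi\chi_j={}&\int\big[(\mathsf D+b_j\cdot\nabla)\varphi+\varepsilon p\cdot\partial_z\varphi+(\tilde u-p_j)\cdot\nabla\varphi\big]\chi_j\\&-\int\varphi^\flat\big[\mathcal E_j+\partial_\theta\tilde\Psi(x_j(\theta))+(\mathsf Tp)_j\big]d\theta .\end{aligned}\tag{4.9}$$

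**The low modes.** Take $\varphi=g^l_j(\theta;z)$ in (4.9), cut off near $y=0$, and sum over $j$. After an integration by parts, the $\tilde\Psi$ term is the integral of $\chi$ against the single layer potential with density $\partial_\theta g^l$. By (4.7) it equals $\langle\mathsf G\partial_\theta g^l,f\rangle+O(\mathcal L)$.

Using (4.2), (4.4) and (4.6)–(4.8), the vector $a=(\langle g^l,f\rangle)_l$ therefore satisfies
$$\dot a=\Lambda a+O(\mathcal L^{3/4}+\varepsilon^\kappa).$$
By (4.3), and since $|a|+|p|\le C\mathcal L^{1/2}$,
$$\frac d{dt}\big(a^*\Sigma^{-1}a\big)\le C|a|(\mathcal L^{3/4}+\varepsilon^\kappa)\le C|a|T^{-15}.$$
Hence $|a|\le CT^{-14}$ for each fixed $m\ge2$.

For the modes $0$ and $1$ we have $\int f_j=0$ and $\int y_jf_j=O(\mathcal L)$, because the true and approximate patches have the same areas and centroids. Negative modes follow by conjugation. So for each $M$ there is $M'$ such that
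$$|f|_M\le C\varepsilon|f|_{M'}+CT^{-14}.$$
Iterating $\kappa$ times, and using $\|f\|_1\le C$, we obtain for every fixed $M$
$$|f|_M\le C_MT^{-14}.\tag{4.10}$$

**The functional $\mathcal L$.** Take $\varphi=\phi_j$ in (4.9) and sum over $j$. The boundary term vanishes. By (4.1), the first term is $O(d\mathcal L+\varepsilon^\kappa)$. By (4.7) and (4.8), the terms containing $p$ are $O((|f|_M+\mathcal L+\varepsilon^\kappa)^2)$. After symmetrization, the remaining term is
$$\iint\mathcal B(x,x')\chi(x)\chi(x'),\qquad\mathcal B=\frac1{2\pi}\operatorname{Im}\frac{\nabla\phi(x)-\nabla\phi(x')}{x-x'},$$
where $\phi=\phi_j$ near the $j$-th boundary.

Replace $x$ and $x'$ by the boundary points with the same angles. Since $\nabla\phi$ is Lipschitz, this changes $\mathcal B$ by at most $C(|\nu|+|\nu'|)/|x-x'|$. By (4.6), it changes the integral by $O(\mathcal L^{5/4})$.

The boundary kernel belongs to $\mathcal P$. On a single patch it is the imaginary part of a quotient of divided differences, with denominator in $1+\varepsilon\mathcal P$. For two different patches, $1/(x-x')\in\varepsilon\mathcal P$. Its contribution is thus $O(|f|_M^2+\varepsilon^\kappa)$. Altogether, by (4.5) and (4.10),
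$$\dot{\mathcal L}\le C\big(|f|_M^2+d\mathcal L+\mathcal L^{5/4}+\varepsilon^\kappa\big)\le CT^{-22},\qquad\text{so}\qquad\mathcal L\le CT^{-21}.$$

**The boundary.** Along a particle on the true boundary, (4.1), (4.6) and (4.8) give
$$|\dot\phi_j|\le C(d^2+\mathcal L^{1/4}+\varepsilon^\kappa)\le CT^{-5}.$$
So $d\le CT^{-4}$.

**The centroids.** Let $\Omega^a(z)$ be the union of the approximate patches. Define
$$I(z)=\frac{\varepsilon^2}\pi\int_{\Omega^a}|x|^2,\qquad H(z)=\frac1{2\pi^2}\iint_{\Omega^a\times\Omega^a}\log|x-x'|-c_\varepsilon .$$
Here $c_\varepsilon$ is $\binom n2\log(1/\varepsilon)$ plus the corresponding self-energies of $n$ unit discs. Then $H\to H_0$ and $I\to I_0$ in $C^1$.

The same integrals over the true patches are conserved. They differ from these by $O(\|\chi\|_1\log(1/\varepsilon))$. So $H(z(t))$ and $I(z(t))$ vary by at most $T^{-9}$, and $z$ stays in a compact subset of $U$.

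All three conditions in (4.5) have been improved, so $t_*=T$. In the original time scale, $|\dot z-V(z)|=|p|/\varepsilon\le T^{-9}$. This proves Theorem 3. ∎

## 5. Proof of Theorem 1

Apply Theorem 3 with $n=4$ and with $\mathcal C$ a compact neighbourhood of $\mathcal M$. Choose the initial centroids as in a standard family, on the level $H=H_*$, $I=I_*$. The centroids depend continuously on the parameter. For small $\varepsilon$ they satisfy the hypotheses of Proposition 6 with $T=\varepsilon^{-N}$ and $\sigma=\varepsilon^{3N}$.

The vorticity stays in a fixed disc and has centre $0$. So (2.1) holds with $\Gamma=4$, an absolute constant $A\ge A_0$, and $Q=Q_0(z)+O(\varepsilon^2)$. Fix a large $\rho_0$ as in Lemma 4, independent of $N$.

Proposition 6, with $G=qe^{2i\vartheta}$, gives a solution satisfying (2.3). By Lemma 4, a fluid particle starting in $B_{2\rho_0}$ satisfies $|x(t)|\ge\rho(t)-1$ for $t\le\varepsilon^{-N}$.

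Join this initial point and the four patches by thin channels, to form a smooth simply connected domain in $B_{2\rho_0}$. If the added area is small enough, the flow changes by less than $1$ on $[0,\varepsilon^{-N}]$. The new patch then has diameter at least $\rho(t)/2$ on that interval.

Given a small $m$, choose $\varepsilon$ by $m=\pi\varepsilon^2/\rho_0^2$. Shrink the patch by the factor in $[2\rho_0,3\rho_0]$ that makes its area exactly $m$. Normalize the vorticity to $1$ by using the time $t'=2\varepsilon^{-2}t$. Since $mt'=2\pi t/\rho_0^2$, the diameter is at least $c(1+mt')^{1/4}$ for $t'\le m^{-N/2}$, with $c$ absolute. As $N$ is arbitrary, the first assertion follows.

Taking $m=t^{-1/N}$ in that assertion gives $\mathcal D(t)\ge ct^{(1-1/N)/4}$ for all large $t$. The bound $\mathcal D(t)\le C(1+t)^{1/4}$ follows from (1.1). ∎

By approximation, the same lower bounds hold for smooth data with $0\le\omega_0\le\mathbf 1_{B_1}$.

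## 6. Proof of Theorem 2

### 6.1. The upper bound

We use a convolution inequality for moments, as [CFW] do for Euler. After translation and scaling, $\mu$ is a probability measure with centre $0$, its initial support lies in $B_1$, and $\alpha\le1$. Then $0\le1-\gamma(r/\alpha)\le\min(1,C/r)$.

Let $M_n=\int|x|^nd\mu$. Conservation of $M_2$ gives $M_1,M_2\le1$. Put $[x,y]=\operatorname{Im}(\bar xy)$, so that $|[x,y]|\le|x|\min(|y|,|x-y|)$. For $n\ge6$, symmetrization gives
$$\frac{\dot M_n}n=\iint\Big(\mathbf 1_{|y|<|x|}\frac{|x|^{n-2}-|y|^{n-2}}{|x-y|^2}\,\gamma\Big(\frac{|x-y|}\alpha\Big)-|x|^{n-4}\Big)[x,y]\,d\mu\,d\mu .$$
The subtracted term integrates to zero because the centre is $0$.

For $|y|\le|x|/2$ the integrand is $O(|x|^{n-4}(|y|+|y|^2))$. For $|y|>|x|/2$, factoring the difference of powers bounds it by $C\sum_{j=2}^{n-4}|x|^j|y|^{n-2-j}$. The constants do not depend on $n$. Hence
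$$\dot M_n\le Cn\Big(M_{n-4}+\sum_{j=2}^{n-4}M_jM_{n-2-j}\Big).$$

Let $R=(16+C't)^{1/4}$ with $C'$ large. We claim that $M_n\le36n^{-2}R^{n-2}$ for all $n\ge2$. For $n\le6$ this follows from $M_6\le1+Ct$ and Hölder's inequality. For $n\ge7$ it holds at $t=0$, and induction gives $\dot M_n\le Cn^{-1}R^{n-6}$, which is at most the derivative of the claimed bound. Letting $n\to\infty$ shows that the support lies in $\bar B_R$. This proves (a).

### 6.2. Set-up for the lower bound

We add light atoms to four heavy ones. The $j$-th light atom is carried outward until a time $T_j$. It must then be stopped, since otherwise it would drain the angular momentum of the heavy atoms. We hold it near a radius $R_j$ by adding a weak feedback term to the target $G$.

The kernel $K_\alpha$ is odd, bounded and $C^{1/2}$. It has the form $ix\,g(|x|)$ with $rg'(r)$ bounded, so the symmetric part of its gradient is bounded. Thus
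$$(K_\alpha(x)-K_\alpha(y))\cdot(x-y)\le C|x-y|^2.\tag{6.1}$$
Treating the cases $|y|\le|x|/2$ and $|y|>|x|/2$ separately, we also have, for $|x|\ge1$,
$$\Big|K_\alpha(x-y)-\frac i{\bar x}-\frac{i\bar y}{\bar x^2}-\frac{i\bar y^2}{\bar x^3}\Big|\le C\frac{1+|y|^4}{|x|^4}.\tag{6.2}$$

By scaling it suffices to treat one value of $\alpha$. Fix it so small that the vector field and energy of four unit atoms are within $\delta/10$ of $V_0$ and $H_0$ in $C^1$ near $\mathcal M$. Below, $o(1)$ refers to $\rho_0\to\infty$. Constants do not depend on $\rho_0$ or on the number of atoms.

Put $R_1=\rho_0$ and $R_{j+1}=R_j^2$. Define $T_j$ by $\rho(T_j)=10R_j$, and put $T_0=0$. Consider solutions
$$\mu=\sum_{i=1}^4\delta_{z_i+\hat z}+\sum_{j=1}^k\mu_j\delta_{x_j},\qquad z\in X_4,\quad\hat z=-\tfrac14\sum\mu_jx_j,\quad0<\mu_j\le R_j^{-9}.$$
The initial points $z(s,0)\in\mathcal M$ are those of a standard family. The points $x_j(0)\in B_{2\rho_0}$ do not depend on $s$. We take $\Gamma=4+\sum\mu_j$ and $Q=\int x^2d\mu$.

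Call a solution *tame* as long as $\rho_0/100\le|x_j|\le R_j^2$ for all $j$. Then $\sum\mu_j|x_j|^4=o(1)$. By conservation of energy and moment of inertia, $z$ is then a $\delta$-solution. Also $Q=Q_0(z)+o(1)$, and (6.2) gives (2.1).

Let $\upsilon_j(t)$ vanish for $t\le T_j+R_j$, rise linearly to $1$ during a time $R_j^2$, and equal $1$ afterwards. Define
$$\Xi_j(t)=R_j^{-1/2}\,\upsilon_j(t)\,x_j(t-R_j)^2\Big(1-\frac{|x_j(t-R_j)|}{R_j}\Big),$$
with $\Xi_j=0$ where $\upsilon_j=0$. As long as $|x_j|/R_j$ has stayed in $[\frac12,\frac32]$ since time $T_j$,
$$|\Xi_j|\le CR_j^{3/2},\qquad|\dot\Xi_j|\le CR_j^{-1/2}.\tag{6.3}$$
In (3.6) take $G=qe^{2i\vartheta}+\sum\dot\Xi_j+Q_0(z)-Q$. Then $|G|\le2q$ under (6.3), and
$$Q=qe^{2i\vartheta}+\frac d{dt}\Big(E+W(z)+\sum_j\Xi_j\Big).\tag{6.4}$$

Let $B$ be as in Lemma 5, with the constant $C_1$ of Lemma 8 below. That constant will not depend on $B$. Call a solution *controlled* up to a time $t^*\ge T_k$ if it is tame with $|E|\le2B$ on $[0,t^*]$, and $\big||x_j(T_j)|-R_j\big|\le2B$ for all $j\le k$.

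### 6.3. Two estimates

**Lemma 7.** For large $\rho_0$, a controlled solution satisfies:

(i) $|x_j|/R_j\in[\frac34,\frac54]$ on $[T_j,t^*]$;

(ii) no fluid trajectory passes from $|x|\le\rho/20$ to $|x|\ge\rho/11$ during $[0,t^*]$;

(iii) $\rho/20\le|x_j|\le CR_j$ on $[0,T_j]$.

In particular, tameness and (6.3) persist for the duration of another word.

*Proof.* Consider a trajectory $x=re^{i\theta}$ with $\rho_0/100\le r\le\rho/2$. Put $\varsigma=2\Gamma(\rho^{-2}-r^{-2})$. Then $|\varsigma|\simeq r^{-2}$ and $\dot\varsigma=O(r^{-6})$, so
$$e^{2i(\vartheta-\theta)}=\frac d{dt}\frac{e^{2i(\vartheta-\theta)}}{i\varsigma}+O(r^{-2}).$$
Insert into (2.2) any decomposition (2.3) with $|b|\le Cr^2$, and integrate the $\dot b$ term by parts. We get
$$\frac d{dt}\Big(\frac{r^4}4+O(r^2)\Big)=2\Gamma\operatorname{Re}\frac b{x^2}+O\Big(|\mathfrak e|+\frac1r\Big).\tag{6.5}$$

For (i), argue up to the first time that some $|x_j|/R_j$ leaves $[\frac12,\frac32]$ after $T_j$. Until then (6.3) holds. For the atom $x_j$, use (6.4) with
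$$b=E+W+\sum_{i\le j}\Xi_i,\qquad\mathfrak e=\sum_{i>j}\dot\Xi_i .$$
Then $b=\Xi_j+O(R_j)$ and $\mathfrak e=O(1/R_j)$. Also $x_j(t-R_j)=x_j(t)+O(1)$ where $\upsilon_j>0$. So the right side of (6.5) is
$$2\Gamma R_j^{-1/2}\upsilon_j\,(1-r/R_j)+O(1/R_j).$$
Between $T_j$ and the time when $\upsilon_j$ reaches $1$, $r$ changes by $O(1/R_j)$. Afterwards the expression above is negative for $r\ge9R_j/8$ and positive for $r\le7R_j/8$. Hence $r$ cannot reach $5R_j/4$ or $3R_j/4$. This proves (i).

For (ii), take $b=E+W$ and $\mathfrak e=\sum\dot\Xi_j$. During a passage through $\rho/20\le r\le\rho/11$ that ends at time $t$, (6.5) bounds the increase of $r^4$ by
$$o(1)\,t+O(\rho(t)^2)=o(\rho(t)^4).$$
The passage would require an increase of at least $(11^{-4}-20^{-4})\rho(t)^4$.

The lower bound in (iii) follows from (ii), since $|x_j(T_j)|>\rho(T_j)/11$. The upper bound follows from $|\frac d{dt}r^4|\le C$. ∎

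**Lemma 8.** There are constants $C_1,\kappa>0$ with the following property, for large $\rho_0$. Suppose a controlled member of the family and another member loosely follow the same sequence of boxes, up to a crossing at time $t'\le t^*$ for the first. Then the second member is tame and satisfies (6.3), up to that crossing and for the duration of another word. Moreover
$$|\Delta z(t)|+\max_j|\Delta x_j(t)|+|\Delta E(t)|\le C_1e^{-\kappa(t'-t)}\qquad(t\le t').\tag{6.6}$$
At their respective last crossings, the values of $\Phi$ differ by at most $1/10$ and those of $E$ by at most $C_1$.

*Proof.* We use induction on the number of crossings. By (6.6) at the preceding crossing and the margins in Lemma 7, the second member stays tame and satisfies (6.3) for another word. It remains to prove the estimates under these conditions.

Put $Y=(\sum\mu_j|\Delta x_j|^2)^{1/2}$ and write $\dot z=V_0(z)+g$. The interaction between heavy and light atoms has Lipschitz constant $o(1)$. By symmetrization and (6.1), the interaction among light atoms contributes at most $C(\sum\mu_j)Y^2$ to $\frac d{dt}Y^2$. Hence
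$$|g|\le\delta,\qquad|\Delta g|\le C\delta(|\Delta z|+Y),\qquad\dot Y\le\delta(|\Delta z|+Y),$$
with $C$ independent of $\alpha$. Also $\sum\mu_j|\dot x_j|^2\le\delta^2$. The system is autonomous, so we may apply these bounds with both clocks reset at the $n$-th crossing.

By variation of constants and transversality, the return map for $(\zeta,t,\Phi,H_0,I_0)$ is then that of $V_0$ plus a term with Lipschitz constant $O(\delta)$. For $V_0$ itself, $H_0$ and $I_0$ are constant, and the increments of $t$ and $\Phi$ depend only on $(\zeta,H_0,I_0)$.

At the $n$-th crossing put
$$\mathsf w_n=\epsilon_1\big(|\Delta t|+|\Delta\Phi|\big)+\epsilon_1^{-1}\big(|\Delta H_0|+|\Delta I_0|\big)+Y .$$
Here $\epsilon_1$ is a small constant depending only on the point vortex system. It is chosen before $\eta$, and we require $\delta\le\epsilon_1^3$.

Up to errors $O(\epsilon_1)(|\Delta\mathsf u_n|+|\Delta\mathsf v_n|+\mathsf w_n)$, one return expands $\Delta\mathsf u_n$ by at least $\lambda$, contracts $\Delta\mathsf v_n$, and does not increase $\mathsf w_n$. Initially $\Delta\mathsf v_0=\mathsf w_0=0$. Therefore
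$$\max(|\Delta\mathsf v_n|,\mathsf w_n)\le|\Delta\mathsf u_n|,\qquad|\Delta\mathsf u_{n+1}|\ge\lambda_1|\Delta\mathsf u_n| .$$
At the last crossing $|\Delta\mathsf u|\le4\eta$, so $|\Delta\Phi|\le4\eta/\epsilon_1\le1/10$. Returning to equal times, we get, for some $\kappa>0$ depending only on the point vortex system,
$$|\Delta z(t)|+Y(t)\le Ce^{-2\kappa(t'-t)} .$$

For a single light atom, (6.1) and the Hölder bound on $K_\alpha$ give
$$\tfrac d{dt}|\Delta x_j|\le o(1)|\Delta x_j|+C\big(|\Delta z|+Y+Y^{1/2}\big).$$
Since $\Delta x_j(0)=0$, it follows that $|\Delta x_j(t)|\le Ce^{-\kappa(t'-t)}$.

Finally, $|\Delta Q|\le C(|\Delta z|+Y)$. The time delay in $\Xi_j$ gives $|\Delta\Xi_j(t)|\le CR_je^{-\kappa R_j}e^{-\kappa(t'-t)}$, which is summable in $j$. By (6.4), the bound on $\Delta E(t)$ follows. Since $\dot E$ is bounded, so does the bound at the two last crossings. ∎

Enlarge $C_1$ so that $C_1-1$ exceeds the oscillation of $E$ during any one word. This fixes $B$. Then fix $\rho_0$ large.

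### 6.4. The induction

At stage $k$ we construct a solution with $k$ light atoms that follows a string ending at a time $t_k\in[T_{k+1}+1,T_{k+1}+C]$. It is controlled up to $t_k$ and satisfies $|E(t_k)|\le B$. Stage $0$ follows by iterating Lemmas 5 and 8 from $E=0$.

Suppose stage $k$ is complete. By (6.3), (6.4) and Lemma 4, some particle starting in $B_{2\rho_0}$ has $|x(T_{k+1})|\ge10R_{k+1}-1$. By Lemma 7(ii), the particle starting at the origin has $|x(T_{k+1})|<R_{k+1}$. So some particle starting in $B_{2\rho_0}$ has $|x(T_{k+1})|=R_{k+1}$. Call it $x_{k+1}$.

Give this particle a positive mass $\mu_{k+1}\le R_{k+1}^{-9}$. Take the mass so small that the solution with the same parameter still loosely follows the string, and that its atoms and $E$ change by at most $2^{-k-1}$ on this time interval. This is possible by continuous dependence, and because $\Xi_{k+1}$ is not yet switched on.

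Apply the covering property in the new system, one box at a time. Lemma 8, applied with the solution just described, shows that the curves involved are $\delta$-solutions. We obtain an interval that realizes the same string, and its members satisfy (6.6) relative to that solution. In particular $|E|\le B+1+C_1$ at the end of the string.

Now iterate Lemma 5, whose hypotheses are supplied by Lemmas 7 and 8, until the time passes $T_{k+2}+1$. After a bounded number of words, $|E|\le B$ at the end of each word. Any parameter in the final interval gives stage $k+1$.

We must check that all these solutions are controlled. When a time $t$ is first reached by steering, $|E(t)|\le B+2C_1$. When atom $j$ is chosen, $|x_j(T_j)|=R_j$. All later stages together change $E(t)$ and the positions at time $t$ by at most
$$\sum_{k:\ t_k\ge t}\big(2^{-k-1}+C_1e^{-\kappa(t_k-t)}\big)\le1+2C_1 .\tag{6.7}$$
Since $B\ge20C_1$, both bounds $2B$ in the definition hold throughout. Tameness is preserved by Lemmas 7 and 8. This completes the induction.

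The series in (6.7) converges, so each atom's trajectory converges locally uniformly as $k\to\infty$. The kernel $K_\alpha$ is bounded and continuous, and $\sum\mu_j<\infty$. The limit is therefore the Euler-$\alpha$ solution whose initial datum is a nonnegative finite measure supported in $\bar B_{2\rho_0}$.

Its four heavy atoms stay in a fixed disc. Given $t$, choose $j$ with $T_j\ge t$. Lemma 7(iii) gives $|x_j(t)|\ge\rho(t)/20$ at every stage $k\ge j$, and hence in the limit. Thus
$$\operatorname{diam}\operatorname{supp}\omega(t)\ge c(1+t)^{1/4}\qquad\text{for all }t\ge0 .\qquad∎$$

## References

- [ALN] D. M. Ambrose, M. C. Lopes Filho, H. J. Nussenzveig Lopes, *Confinement of vorticity for the 2D Euler-α equations*, arXiv:1802.10161.
- [BM] P. Buttà, C. Marchioro, *Long time evolution of concentrated Euler flows with planar symmetry*, SIAM J. Math. Anal. 50 (2018).
- [CFW] D. Cao, J. Fan, G. Wang, *An improved bound on the support diameter of nonnegative planar Euler vorticity*, arXiv:2609.16869.
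- [FGL] J. Fan, D. Guo, X. Luo, *Large diameter growth for vortex patches*, arXiv:2611.23059.
- [Gal] Th. Gallay, *Interaction of vortices in weakly viscous planar flows*, Arch. Ration. Mech. Anal. 200 (2011).
- [GT] V. Gelfreich, D. Turaev, *Unbounded energy growth in Hamiltonian systems with a slowly varying parameter*, Comm. Math. Phys. 283 (2008).
- [HHM] Z. Hassainia, T. Hmidi, N. Masmoudi, *Rigorous derivation of the leapfrogging motion for planar Euler equations*, Invent. Math. (2025).
- [ISG] D. Iftimie, T. Sideris, P. Gamblin, *On the evolution of compactly supported planar vorticity*, Comm. Partial Differential Equations 24 (1999).
- [Mar] C. Marchioro, *Bounds on the growth of the support of a vortex patch*, Comm. Math. Phys. 164 (1994).
- [Mey] D. Meyer, *Long time confinement of multiple concentrated vortices*, arXiv:2506.01477.
- [MP] C. Marchioro, M. Pulvirenti, *Mathematical Theory of Incompressible Nonviscous Fluids*, Springer, 1994.
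- [NMA] M. Nicol, I. Melbourne, P. Ashwin, *Euclidean extensions of dynamical systems*, Nonlinearity 14 (2001).
- [OS] M. Oliver, S. Shkoller, *The vortex blob method as a second-grade non-Newtonian fluid*, Comm. Partial Differential Equations 26 (2001).
- [Pal] K. J. Palmer, *Exponential dichotomies and transversal homoclinic points*, J. Differential Equations 55 (1984).
- [Ser] Ph. Serfati, unpublished manuscript (1998), as reported in [ALN, CFW].
- [SV] T. Sideris, L. Vega, *Stability in $L^1$ of circular vortex patches*, Proc. Amer. Math. Soc. 137 (2009).
- [WP] Y. H. Wan, M. Pulvirenti, *Nonlinear stability of circular vortex patches*, Comm. Math. Phys. 99 (1985).
- [Zig] S. L. Ziglin, *Nonintegrability of a problem on the motion of four point vortices*, Soviet Math. Dokl. 21 (1980).
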